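\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{exam}[equation]{Example}
\newtheorem{problem}[equation]{Open Problem}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\T{\mathbb T}
\newcommand\m{\mathcal M}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{M\"untz-Sz\'asz and Fabry Theorems\\ in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
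We prove a Clarkson-Erd\H{o}s theorem in $d$ variables, valid on every set of positive measure. We characterize the sets of integer exponents for which Fabry's gap theorem holds, and those whose monomials are locally complete in the holomorphic functions. In each case what matters is how many exponents lie on a line.
\end{abstract}

\section{Introduction}
Which functions of several variables can be approximated using a prescribed set of monomials? For $\Lambda\subseteq\Z^d$, let $\m(\Lambda)$ be the linear span of the functions
\[
x^\la=x_1^{\la_1}\cdots x_d^{\la_d},\qquad \la\in\Lambda .
\]
We write $\N=\{0,1,\dots\}$, $|w|=\max|w_i|$, $|w|_1=\sum|w_i|$ and $\one=(1,\dots,1)$. For a positive integer $N$, let $B_N=\{\la\in\Z^d:|\la|\le N\}$. Throughout the paper we fix a number
\[
0<\alpha<\frac1{d+1}.
\]
\begin{defin}
Let $L_\Lambda(N)$ be the largest number of points of $\Lambda\cap B_N$ that lie on one line (or $1$, if this set is empty). Let
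\[
W(\Lambda)=\sum_{j=0}^\infty\left(\frac{L_\Lambda(2^j)}{2^j}\right)^{\alpha}.
\]
\end{defin}
We shall show that $L_\Lambda$ takes over the role that the counting function plays in one variable.

\subsection{Earlier Results}
We begin with three theorems about the case $d=1$.

\begin{exam}\label{exce}{\bf The M\"untz-Sz\'asz and Clarkson-Erd\H{o}s Theorems.}
For $\Lambda\subseteq\N$, the space $\m(\Lambda)$ is dense in $L^2([0,1])$ exactly when $\sum_{\la\in\Lambda}1/(\la+1)$ diverges. If the sum converges, every function in the closure extends holomorphically to the unit disc $\D$ \cite{ce}. Borwein and Erd\'elyi \cite{be} carried both statements over to arbitrary sets of positive measure, by proving a Remez inequality whose constant does not depend on the degree.
\end{exam}

\begin{exam}\label{exam}{\bf Asymptotic M\"untz-Sz\'asz Theorems.}
The limit of a sequence of subspaces $\m_n$ is the set of $f$ with ${\rm dist}(f,\m_n)\to0$. Agler and McCarthy \cite{am} described all limits of finite spans of monomials in $L^2([0,1])$. For instance, $\m(\{n+1,\dots,2n\})$ tends to $L^2([\rho,1])$ for some $\rho\in(0,1)$. Their description rests on the factorization of inner functions, which is not available in the polydisc.
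\end{exam}

\begin{exam}{\bf The Fabry-P\'olya Theorem.}
Every power series with exponents in $\Lambda$ has its circle of convergence as a natural boundary if and only if $\Lambda$ has density zero. See \cite{bie}.
\end{exam}

Much less is known for $d\ge2$. Korevaar and Hellerstein \cite{kh}, Ronkin \cite{ron} and Berndtsson \cite{ber} proved uniqueness theorems, and hence completeness of monomials, under hypotheses of positive density. Other conditions for completeness are in \cite{ok,kro}, and Hellerstein \cite{hel} showed that completeness in $L^q([0,1]^d)$ can depend on $q$. Gap theorems are known when the gaps are in the degrees of a homogeneous or Hartogs expansion \cite{sic,tuy}, and under strong sparseness hypotheses \cite{jor,bs}.

\subsection{A Clarkson-Erd\H{o}s Theorem}
The \emph{domain of convergence} of a power series is the interior of the set where it converges absolutely.

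\begin{thm}\label{thmce}
Let $\Lambda\subseteq\N^d$ satisfy $W(\Lambda)<\infty$.

(i) For $0<\rho<1$ and $\e>0$ there is a constant $C=C(\Lambda,\rho,\e)$ such that
\[
\sum_\la|a_\la|\,\rho^{|\la|_1}\le C\sup_E|p|
\]
for every $p=\sum a_\la x^\la$ in $\m(\Lambda)$ and every $E\subseteq[\rho,1]^d$ of measure at least $\e$.

(ii) Let $E\subseteq[0,1]^d$ have positive measure. If a sequence in $\m(\Lambda)$ converges a.e.\ on $E$, its limit is given a.e.\ by a power series with exponents in $\Lambda$, whose domain of convergence contains almost every point of $E$. In particular $\m(\Lambda)$ is not dense in $L^q(E)$ for any $q>0$, nor in $C(E)$ when $E$ is compact.

(iii) The closure of $\m(\Lambda)$ in $L^2([0,1]^d)$ consists of those $f$ in $L^2([0,1]^d)$ that extend holomorphically to $\D^d$ with Taylor exponents in $\Lambda$.

Conversely, if (iii) holds for a set $\Lambda\subseteq\N^d$, then $L_\Lambda(N)=o(N)$.
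\end{thm}

The theorem applies whenever
\begin{equation}\label{eqlog}
L_\Lambda(N)=O\big(N/(\log N)^A\big)\qquad\text{for some }A>d+1.
\end{equation}
Only the power of the logarithm could be improved. Indeed, if $\Lambda$ is the $d$-fold product of $\{\lfloor n\log n\rfloor:n\ge1\}$, then $\m(\Lambda)$ is dense and $L_\Lambda(N)=O(N/\log N)$.

No separation or product structure is assumed, and the sets can be very large. If each $\la$ with $|\la|\ge3$ is chosen independently with probability $(\log|\la|)^{-A}$, then almost surely \eqref{eqlog} holds and $\Lambda\cap B_N$ has about $N^d/(\log N)^A$ points.

\subsection{Limits of Finite Monomial Spaces}
The interval $[0,\rho]$ in Example \ref{exam} has a counterpart in every dimension.

\begin{thm}\label{thmas}
There is a constant $C=C(d,\alpha)$ with the following property. Let $S_n$ be finite subsets of $\N^d$ with $w=\sup_nW(S_n)<\infty$, and let $\rho=e^{-Cw}$. Then every $f$ in the limit of $\m(S_n)$ in $L^2([0,1]^d)$ agrees a.e.\ on $[0,\rho)^d$ with a function holomorphic on $\rho\D^d$. If $\min\{|\la|:\la\in S_n\}\to\infty$, then $f$ vanishes a.e.\ on $[0,\rho]^d$.
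\end{thm}

\subsection{The Gap Theorem}
A power series with domain of convergence $\Omega$ is \emph{regular} at a point of $\partial\Omega$ if there is a holomorphic function on a neighborhood $U$ of the point that agrees with the series on $U\cap\Omega$.

\begin{thm}\label{thmfab}
For $\Lambda\subseteq\N^d$, the following are equivalent.

(i) $L_\Lambda(N)=o(N)$.

(ii) No power series with exponents in $\Lambda$ is regular at any boundary point of its domain of convergence.
\end{thm}

\subsection{Characterization of locally complete sets}
For holomorphic approximation we can treat every set of integer exponents. Call a line \emph{$\e$-rich} for $\Lambda$ if, for some $N$, it contains at least $\e N$ points of $\Lambda\cap B_N$. For a primitive vector $v\in\Z^d$, the $\e$-rich lines parallel to $v$ form a subset $\Lambda_{v,\e}$ of $\Z^d/\Z v\cong\Z^{d-1}$.

\begin{defin}
A subset of $\Z$ is \emph{thin} if it has density zero. For $d\ge2$, a set $\Lambda\subseteq\Z^d$ is \emph{thin} if $\Lambda_{v,\e}$ is thin for every primitive $v$ and every $\e>0$.
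\end{defin}
By induction, thinness passes to subsets and is invariant under $GL(d,\Z)$. So the choice of the isomorphism with $\Z^{d-1}$ is immaterial. For $0<r<\pi$, let $U_r=\{(e^{\zeta_1},\dots,e^{\zeta_d}):|\zeta|<r\}$.

\begin{thm}\label{thmthin}
For $\Lambda\subseteq\Z^d$, the following are equivalent.

(i) For some $r$, the space $\m(\Lambda)$ is dense in the holomorphic functions on $U_r$.

(ii) For some $\tau>0$, every entire function $F(w)=O(e^{\tau|w|})$ on $\C^d$ that vanishes on $\Lambda$ is zero.

(iii) $\Lambda$ is not thin.
\end{thm}
Counting points cannot decide this question. The set $\{(m,n)\in\N^2:2^m\le n\le2^{m+1}\}$ has only $O(N)$ points in $B_N$ and is not thin, whereas every set with $L_\Lambda(N)=o(N)$ is thin.

\subsection{The main idea}
All four theorems come from one interpolation theorem. Given $N$, say that a polynomial $P$ on $\C^d$ has \emph{size at most $k$} if $\deg P\le k$ and $|P(w)|\le e^k$ for $|w|\le N$.

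\begin{thm}\label{thmint}
There is a constant $C_0=C_0(d,\alpha)\ge1$ with the following property. Suppose that $S\subseteq B_N$ has at most $L$ points on any line. Then for each $\la\in S$ there is a polynomial of size at most
\[
C_0\,N\,(L/N)^{\alpha}
\]
that equals $1$ at $\la$ and vanishes on the rest of $S$.
\end{thm}
The exponent $\alpha$ cannot exceed $1/d$, since a random $S$ can have about $LN^{d-1}$ points.

\begin{cor}\label{cortn}
Let $S$ be as in Theorem \ref{thmint}, and let $p\in\m(S)$ be nonzero. The zeros of $p$ in $(\C\setminus\{0\})^d$ have multiplicity at most $C_0N^{1-\alpha}L^\alpha$. If $E\subseteq\T^d$ has normalized measure at least $\e$, then
\[
\sup_{\T^d}|p|\le\exp\big(C(d,\alpha,\e)N^{1-\alpha}L^\alpha\big)\sup_E|p| .
\]
\end{cor}
In the Tur\'an inequalities of Nazarov \cite{naz} and Fontes-Merz \cite{fm}, the exponent is the number of terms, or the number of distinct coordinates of the frequencies. These can be of order $N$ or more even when $L=2$. The case $L=2$ includes Laplace eigenfunctions of frequency $N$ on $\T^d$, which therefore vanish to order $O(N^{1-\alpha})$. For $d\ge5$, Germain, Moyano and Zhu \cite{gmz} gave an upper bound linear in $N$, and examples of order $N^{1-1/(d-1)}$.

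The proof of Theorem \ref{thmint} is arithmetic. A set with few collinear points has many distinct residues modulo some prime much smaller than $N$. This produces an interpolation determinant that is a nonzero integer, and so is not small. Integer determinants are used in a similar spirit by Bombieri and Pila \cite{bp}. Arithmetic cannot be avoided, as the next example shows.

\begin{exam}
Let $\omega\in(0,1)$ be irrational. The exponents $(n,n^\omega)$, $n\ge1$, are separated, and no three are collinear. Yet their monomials span a dense subspace of $C(K)$ for every compact $K\subset(0,\infty)^2$. For suppose that $F(w)=\int_Kx^w\,d\mu$ vanishes at these exponents. Carlson's theorem, applied to $F(z+1,(z+1)^\omega)$, gives $F(e^u,e^{\omega u})=0$ for all $u\in\C$. Adding multiples of $2\pi i$ to $u$ shows that $F(e^u,\cdot)$ vanishes on a circle. So $F=0$ and $\mu=0$.
\end{exam}

Theorems \ref{thmfab} and \ref{thmthin} are exact, but we do not obtain a necessary and sufficient condition for density in $L^2([0,1]^d)$.
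\begin{problem}
For which $A$ does the bound in \eqref{eqlog} imply the conclusions of Theorem \ref{thmce}? Does Theorem \ref{thmint} hold for all $\alpha<1/d$?
\end{problem}

\section{Interpolation on Lattice Sets}
In this section $C$ and $c$ are positive constants that depend only on $d$ and on the fixed exponents. Sizes add when polynomials are multiplied. Multiplication by a constant of modulus $e^u\ge1$ adds at most $u$ to the size, and summing $R$ polynomials adds at most $\log R$.

\subsection{One Variable}
\begin{lem}\label{lemone}
Let $d=1$, $T\subseteq B_N$, $z\in B_N$ and $0<a<1$. There is a polynomial of size at most $CN(\#T/N)^a$ that equals $1$ at $z$ and vanishes on $T\setminus\{z\}$.
\end{lem}
\begin{proof}
Take the product of $(w-t)/(z-t)$ over the $m$ points of $T\setminus\{z\}$. The numbers $|z-t|$ take each positive integer value at most twice. So the product is bounded by $(4N)^m/m!$ for $|w|\le N$, and its size is at most $m\log(4eN/m)$.
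\end{proof}
Taking a product over the coordinates gives, in any dimension, a polynomial of size at most $CN$ that equals $1$ at $z$ and vanishes on the rest of $B_N$. We call it the \emph{trivial polynomial}.

\subsection{Residues Modulo a Prime}
We use the following theorem of Han, Krause, Lacey and Yang \cite[Theorem 1.1]{hkly}. Let $1<q<2$, let $I$ be an interval of $X$ integers, and let $2I$ be its double, extended to the left. Then the operator
\[
f\mapsto\sum_{2<p\le X}(\log p)\,f(\,\cdot-p)\qquad(p\text{ prime})
\]
has norm at most $C_qX^{2-2/q}$ from $\ell^q(2I)$ to $\ell^{q'}(I)$, where $q'=q/(q-1)$.

Let $A\subset\Z$ be finite, $K\ge2$ and $0<s<1$. Take $X=\lceil2K\rceil$ and $2/q=1+s$, apply the operator to $\chi_A$, and pair with $\chi_{A\cap I}$. The result is at most $CK^{1-s}\#(A\cap2I)^{1+s}$. Summing over a partition of $\Z$ into intervals $I$, we get
\begin{equation}\label{eqprime}
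\sum_{K<p\le2K}\#\{n\in A:n+p\in A\}\le C\,\#A\left(\frac{\#A}K\right)^s\frac K{\log K}.
\end{equation}

\begin{lem}\label{lemstep}
For $0<s<1$ there is $c_0=c_0(d,s)>0$ with the following property. Let $2\le K\le N$, and let $V=\{v\in\Z^d:0<|v|\le2N/K\}$. Suppose that $T\subseteq B_N$ has at least four points, that it has at most $L$ points on each line parallel to a vector in $V$, and that
\begin{equation}\label{eqsmall}
(N/K)^d(L/K)^s\le c_0 .
\end{equation}
Then for every $z\in B_N$ there is a polynomial of size at most $CK\log(eN/K)$ that equals $1$ at $z$ and vanishes at $\#T/12$ or more points of $T$.
\end{lem}
\begin{proof}
If two points of $T$ are congruent modulo a prime $p\in(K,2K]$, their difference is $pv$ with $v\in V$. For each $v\in V$, apply \eqref{eqprime} to the intersections of $T$ with the cosets of $\Z v$. This gives
\[
\sum_{K<p\le2K}\ \sum_{v\in V}\#\{t\in T:t+pv\in T\}\le C(N/K)^d(L/K)^s\,\#T\,\frac K{\log K}.
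\]
There are at least $cK/\log K$ primes in $(K,2K]$. So if $c_0$ is small, there are such a prime $p$ and a set $T_0\subseteq T$ of $R\ge\#T/2$ points that are pairwise incongruent modulo $p$.

For $t\in T_0$, let
\[
P_t(w)=\prod_{i=1}^d\binom{w_i-t_i-1}{p-1}.
\]
For $|w|\le N$ each factor is bounded by $(4N)^{p-1}/(p-1)!$, so $P_t$ has size at most $H=CK\log(eN/K)$. For $n\in\Z$, the integer $\binom{n-1}{p-1}$ is congruent modulo $p$ to $1$ if $p$ divides $n$, and to $0$ otherwise. Hence the integer matrix $(P_t(u))_{t,u\in T_0}$ is congruent to the identity, and its determinant has modulus at least $1$.

Let $D_r>0$ be the largest modulus of an $r\times r$ minor of this matrix, and let $m=\lfloor R/2\rfloor\ge1$. Then
\[
\prod_{r=m+1}^R\frac{D_{r-1}}{D_r}=\frac{D_m}{D_R}\le(Re^H)^m\le(Re^H)^{R-m}.
\]
So $D_{r-1}/D_r\le Re^H$ for some $r>m$. Choose an $r\times r$ submatrix that attains $D_r$, and let $T_1$ be its set of points $u$. By Cramer's rule, the entries of its inverse are bounded by $Re^H$. Therefore every function from $T_1$ to $\{0,1\}$ is the restriction of a polynomial of size at most $2H+3\log R$. As $R\le p^d$, this is at most $CH$.

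Split $T_1$ into two parts, each with at least $\lfloor r/2\rfloor\ge r/3\ge\#T/12$ points. Let $Q$ be a polynomial as above that is $0$ on one part and $1$ on the other. One of $Q$ and $1-Q$ has modulus at least $1/2$ at $z$. Divide it by its value there.
\end{proof}

\subsection{Reduction to Hyperplanes}
Repeating Lemma \ref{lemstep} until $T$ is exhausted would lose a factor $\log N$, and this is too much for Theorems \ref{thmfab} and \ref{thmthin}. The next lemma avoids the loss. It makes no assumption about lines.

\begin{lem}\label{lemhyp}
For $0<b<1$ there are $\gamma,C>0$, depending on $d$ and $b$, with the following property. If $T\subseteq B_N$, $\#T\le\sigma N^d$ and $z\in B_N$, there is a polynomial $P$ of size at most $C\sigma^\gamma N$ such that $P(z)=1$ and $\{t\in T:P(t)\ne0\}$ is covered by at most $CN^b$ affine hyperplanes.
\end{lem}
\begin{proof}
We use induction on $d$. For $d=1$ a hyperplane is a point, and Lemma \ref{lemone} applies. Let $d\ge2$, and let $\gamma'$ be the exponent for $d-1$ and $b/4$. Choose $a>0$ with
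\[
a(d+2)\le\gamma'/2,\qquad ad^2\le b/4,\qquad a(2d+1)<1/2.
\]
We may assume that $\#T=\sigma N^d\ge1$. We claim that a twelfth of $T$ can be covered by $CN^{3b/4}$ hyperplanes together with the zero set of a polynomial of size at most $C\sigma^{a/2}N$ that equals $1$ at $z$. Granting this, apply it repeatedly to the points not yet covered, and multiply the polynomials. There are at most $C\log(3N)$ steps, and the sizes are dominated by a geometric series. This proves the lemma with $\gamma=a/2$.

To prove the claim, let $\sigma_0$ be a small constant. If $\sigma\ge\sigma_0$, use the trivial polynomial and one hyperplane through $z$. If $\sigma<\sigma_0$, then $N$ is large, since $\sigma\ge N^{-d}$. Put
\[
K=\sigma^aN\ge N^{1/2},\qquad L=\sigma^{1/2}N,
\]
and let $V$ be as in Lemma \ref{lemstep}. Then $\#V\le C\sigma^{-ad}\le CN^{b/4}$.

For $v\in V$, let $T_v$ consist of the points of $T$ whose line in direction $v$ contains more than $L$ points of $T$. Choose $i$ with $v_i\ne0$, and let $\pi(w)=(v_iw_j-v_jw_i)_{j\ne i}$. This map has kernel $\C v$, sends $\Z^d$ into $\Z^{d-1}$, and sends the polydisc of radius $N$ into that of radius
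\[
N'=2|v|N\le4\sigma^{-a}N\le4N^2 .
\]
Also $\#\pi(T_v)\le\#T/L\le\sigma^{1/2}(N')^{d-1}$. Apply the inductive hypothesis to $\pi(T_v)$ and $\pi(z)$, and compose with $\pi$. We obtain a polynomial of size at most $C\sigma^{\gamma'/2-a}N$ that equals $1$ at $z$ and vanishes on $T_v$ outside $CN^{b/2}$ hyperplanes. The product over $v\in V$ has size at most $C\sigma^aN$, and it vanishes on $\bigcup T_v$ outside $CN^{3b/4}$ hyperplanes.

It remains to cover a twelfth of $T'=T\setminus\bigcup T_v$. If $\#T'\le3$, use three hyperplanes. Otherwise apply Lemma \ref{lemstep} to $T'$ with $s=1/2$. The left side of \eqref{eqsmall} is $\sigma^{1/4-a(d+1/2)}$, which is at most $c_0$ if $\sigma_0$ is small. The resulting polynomial has size at most $C\sigma^{a/2}N$.
\end{proof}

\subsection{Proof of Theorem \ref{thmint}}
\begin{proof}
We use induction on $d$, starting from Lemma \ref{lemone}. Let $d\ge2$, $\eta=L/N\ge1/N$ and $\Delta=\eta^\alpha N\ge N^{2/3}$. Because of the trivial polynomial, we may assume that $\eta$ is less than a small constant, so that $N$ is large.

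It suffices to show that for every $g:S\to\C$ with $\max|g|=1$ there is a polynomial $P$ of size at most $C\Delta$ such that
\begin{equation}\label{eqdual}
\Big|\sum_{u\in S}g(u)P(u)\Big|\ge1 .
\end{equation}
Indeed, the restrictions of the polynomials of that size form a compact, convex, balanced subset of $\C^S$. By \eqref{eqdual}, no linear functional strictly separates it from the indicator function of a point.

Fix $g$, and choose $z\in S$ with $|g(z)|=1$. Choose $\alpha<\alpha'<1/(d+1)$, and then $s<1$ with $s(1-\alpha')>d\alpha'$. With $K=\eta^{\alpha'}N$, the left side of \eqref{eqsmall} is $\eta^{s(1-\alpha')-d\alpha'}$. So Lemma \ref{lemstep} applies to every subset of $S$ with at least four points.

Let $\gamma$ be the exponent in Lemma \ref{lemhyp} for $b=1/3$. Apply Lemma \ref{lemstep} repeatedly, each time to the points of $S$ where none of the earlier polynomials vanishes. After $C\log(1/\eta)$ steps, at most $\max(3,\eta^{1/\gamma}N^d)$ points remain. If more than three remain, apply Lemma \ref{lemhyp} to them. The product $P_1$ of all these polynomials has size at most
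\[
C\eta^{\alpha'}N\log^2(1/\eta)+C\eta N\le C\Delta .
\]
The function $h=gP_1$ on $S$ satisfies $|h(z)|=1$, and its support $S_1$ is covered by hyperplanes $H_1,\dots,H_M$ with $M\le CN^{1/3}$.

We may assume that each $H_i$ is spanned by points of $B_N$. Then it is the zero set of an affine function $\ell_i$ with integer coefficients bounded by $CN^d$. For $t\in S_1$, let $A(t)$ be the intersection of those $H_i$ that contain $t$, and let
\[
Q_t=\prod_{i\,:\,t\notin H_i}\frac{\ell_i}{\ell_i(t)} .
\]
The denominators are nonzero integers, so $Q_t$ has size at most $CM\log N\le C\Delta$. The affine space $A(t)$ lies in a hyperplane, and deleting a suitable coordinate is injective on that hyperplane. So by the inductive hypothesis there is a polynomial $R_t$ of size at most $C\Delta$ that equals $1$ at $t$ and vanishes on the rest of $S\cap A(t)$. Choose $\Gamma\le C\Delta$ so that
\[
2\,\#S\,\max_S|Q_tR_t|\le e^\Gamma\qquad\text{for all }t\in S_1 .
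\]

Now let $t\in S_1$ maximize $|h(t)|e^{\Gamma\dim A(t)}$. Comparison with $z$ gives $|h(t)|\ge e^{-d\Gamma}$. Suppose that $u\in S_1\setminus\{t\}$ and $Q_t(u)R_t(u)\ne0$. Then every $H_i$ through $u$ passes through $t$, so $A(u)\supseteq A(t)$. Moreover $u\notin A(t)$. Hence $\dim A(u)>\dim A(t)$, and so $|h(u)|\le e^{-\Gamma}|h(t)|$. It follows that
\[
\Big|\sum_{u\in S}g(u)P_1(u)Q_t(u)R_t(u)\Big|\ge\tfrac12|h(t)|\ge\tfrac12e^{-d\Gamma}.
\]
Thus $P=2e^{d\Gamma}P_1Q_tR_t$ satisfies \eqref{eqdual}.
\end{proof}

\section{Inequalities for Exponential Sums}
We now substitute $x=e^\zeta$, coordinate by coordinate, and study finite sums
\begin{equation}\label{eqG}
G(\zeta)=\sum_\la a_\la e^{\la\cdot\zeta}.
\end{equation}
Let $Q(t,r)$ be the cube $\{u\in\R^d:|u-t|\le r\}$.

\subsection{Two Local Estimates}
\begin{lem}\label{lemtur}
Suppose that the exponents of $G$ lie in $B_N$, with at most $L$ on a line, and let $k\ge C_0N(L/N)^\alpha$. Then for every $t\in\C^d$,
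\[
\max_\la|a_\la e^{\la\cdot t}|\le2^de^k\sup_{|\zeta-t|\le2k/N}|G(\zeta)| .
\]
\end{lem}
\begin{proof}
Let $P(w)=\sum c_\nu w^\nu$ be the polynomial that Theorem \ref{thmint} gives for $\la$. Then
\begin{equation}\label{eqder}
a_\la e^{\la\cdot t}=\sum_{|\nu|_1\le k}c_\nu\,\partial^\nu G(t).
\end{equation}
By Cauchy's estimates, $|c_\nu|\le e^kN^{-|\nu|_1}$ and $|\partial^\nu G(t)|\le\nu!\,(N/2k)^{|\nu|_1}\sup|G|$. Now use $\nu!\le k^{|\nu|_1}$ and $\sum_\nu2^{-|\nu|_1}=2^d$.
\end{proof}

The second estimate is a standard form of the two constants theorem.
\begin{lem}\label{lemtwo}
For $\e>0$ there is $\theta=\theta(d,\e)\in(0,1)$ such that, if $f$ is entire and $E$ fills a proportion at least $\e$ of $Q(t,r)$, then
\[
\sup_{|\zeta-t|\le r}|f|\le\Big(\sup_{E\cap Q(t,r)}|f|\Big)^\theta\Big(\sup_{|\zeta-t|\le2r}|f|\Big)^{1-\theta}.
\]
\end{lem}
\begin{proof}
We may assume that $t=0$, $r=1$, that $E$ is a compact subset of the cube, and that the last supremum is $1$. Let $d=1$, and let $u$ be the Green potential, in the disc of radius $2$, of Lebesgue measure on $E$. It is continuous, harmonic off $E$, and zero on the boundary. There are absolute constants with $u\le C$ everywhere and $u\ge c\e$ for $|\zeta|\le1$. The maximum principle gives $\log|f|\le(u/C)\log\sup_E|f|$, as required.

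For $d>1$, the points $t'\in[-1,1]^{d-1}$ over which $E$ fills a proportion at least $\e/2$ of the fiber themselves make up a proportion at least $\e/2$. Apply the case $d=1$ on these fibers, and then use induction.
\end{proof}

\subsection{A Remez Inequality}
Let $\Lambda\subseteq\N^d$ have $W(\Lambda)<\infty$. For $j\ge0$ define
\[
\delta_j=C_0\sum_{i\ge0}2^{-|i-j|/2}\left(\frac{L_\Lambda(2^i)}{2^i}\right)^\alpha,\qquad k_j=2^j\delta_j .
\]
Then
\begin{equation}\label{eqk}
\sum_j\delta_j\le6C_0W(\Lambda),\qquad k_0\ge1,\qquad\sqrt2\,k_j\le k_{j+1}\le3k_j .
\end{equation}
Lemma \ref{lemtur} applies to exponents in $\Lambda\cap B_{2^j}$, with $k=k_j$. We combine it with Borel's growth lemma for the maximal term, as in the Wiman-Valiron theory of gap series.

\begin{prop}\label{proprem}
For $\e>0$ there is $C_1=C_1(d,\e)$ with the following property. Let $J\ge0$ and $D\ge C_1\sum_{j\ge J}\delta_j$, and let $E\subseteq[0,D]^d$ have measure at least $\e D^d$. Then every sum \eqref{eqG} with exponents in $\Lambda$ satisfies
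\[
\max_\la|a_\la|\le e^{C_1k_J}\sup_E|G| .
\]
\end{prop}
\begin{proof}
Consider the points $t\in E$ for which $E$ fills a proportion less than $\e'$ of some cube $Q(t,r)$ with $r\le D$. By the Besicovitch covering theorem they have measure at most $C(d)\e'D^d$. Choose $\e'=\e'(d,\e)$ so that the set $E_0$ of the other points of $E$ has measure at least $\e D^d/2$. By Fubini's theorem there is a line $t(s)=t^0+s\one$ such that
\[
\Sigma=\{s\in\R:t(s)\in E_0\}
\]
has measure at least $2^{-d}\e D$. Let $\theta=\theta(d,\e')$ be as in Lemma \ref{lemtwo}, and let $\kappa=\theta/4$.

Normalize $G$ so that $\sup_E|G|=1$, and suppose that the conclusion fails. The function
\[
m(s)=\max_\la\big(\log|a_\la|+\la\cdot t(s)\big)
\]
is nondecreasing, and $m(s)>C_1k_J$ on $\Sigma$. For $s\in\Sigma$, let $j=j(s)$ be the largest integer with $k_j\le\kappa m(s)$. If $C_1\ge1/\kappa$, then $j\ge J$, and
\begin{equation}\label{eqm}
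k_j\le\kappa m(s)<3k_j .
\end{equation}
Let $r_j=(4+12/\kappa)\delta_j$, and call $s\in\Sigma$ \emph{bad} if $m(s+r_{j(s)})>(1+\kappa)m(s)$. For fixed $j$, the values $m(s)$ allowed by \eqref{eqm} are covered by $C(\kappa)$ intervals of the form $[u,(1+\kappa)u]$. The bad points with $j(s)=j$ and with $m(s)$ in one such interval form a set of diameter at most $r_j$. So the bad points have outer measure at most $C(\kappa)\sum_{j\ge J}r_j$. If $C_1$ is large, this is less than $2^{-d}\e D$.

Fix $s\in\Sigma$ that is not bad, and write $t=t(s)$, $m=m(s)$, $j=j(s)$, $N=2^j$ and $\delta=\delta_j$. By \eqref{eqk}, $N\le k_j^2\le m^2$. Since $m>C_1$, we may assume that $m\ge1$ and $(2N)^d\le e^{\kappa m}$. By \eqref{eqm}, $r_j-4\delta\ge4m/N$. Hence
\[
|a_\la e^{\la\cdot\zeta}|\le\exp\big((1+\kappa)m-4m|\la|_1/N\big),\qquad|\zeta-t|\le4\delta .
\]
Let $G_N$ be the part of $G$ with $|\la|\le N$. On this polydisc $|G_N|\le e^{(1+2\kappa)m}$, and
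\[
\sum_{|\la|>N}|a_\la e^{\la\cdot\zeta}|\le e^{(\kappa-2)m}\sum_{\la\in\N^d}e^{-|\la|_1/N}\le e^{(\kappa-2)m}(2N)^d\le1 .
\]
So $|G_N|\le2$ on $E\cap Q(t,2\delta)$, and the term of modulus $e^m$ at $t$ belongs to $G_N$. As $2\delta\le D$ and $t\in E_0$, Lemmas \ref{lemtur} and \ref{lemtwo} give
\[
e^m\le2^de^{\kappa m}\,2^\theta e^{(1-\theta)(1+2\kappa)m}\le2^{d+1}e^{(1-\kappa)m}.
\]
This is false if $C_1$ is large.
\end{proof}

\subsection{Rich Lines}
The converse statements come from divided differences along a line.
\begin{lem}\label{lemrich}
Suppose that $\Lambda\subseteq\N^d$ and $\limsup L_\Lambda(N)/N>0$. Then there are $c>0$, integers $N_1<N_2<\cdots$ and polynomials $p_j\in\m(\Lambda)$ with disjoint sets of exponents, such that the exponents of $p_j$ satisfy $cN_j\le|\la|\le N_j$, its largest coefficient has modulus $1$, and
\[
|p_j(e^\zeta)|\le e^{-cN_j}\qquad\text{whenever }\re\zeta_i\le c\text{ and }|\im\zeta_i|\le c\text{ for all }i.
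\]
\end{lem}
\begin{proof}
For some $\e>0$ and arbitrarily large $N$ there are $\la^0,v\in\Z^d$, $v\ne0$, such that $A=\{n\in\Z:\la^0+nv\in\Lambda\cap B_N\}$ has at least $\e N$ elements. Let $R=\e N/4$. At least $\e N/3$ elements of $A$ are at distance $R$ or more from both ends of $A$. As $A$ has diameter at most $N$, some interval of length $R/2$ contains $m+1$ of these elements, say $n_0,\dots,n_m$, with $m\ge c(\e)N$. The points $\la^0+(n_i\pm R)v$ lie in $[0,N]^d$. So $R|v|\le N$ and $|\la^0+n_iv|\ge R$.

Choose $b_0,\dots,b_m$ with $\max|b_i|=1$ and $\sum b_in_i^l=0$ for $0\le l<m$. Let $p(x)=\sum b_ix^{\la^0+n_iv}$. For $\zeta$ as in the statement, the function $n\mapsto e^{(\la^0+nv)\cdot\zeta}$ is bounded by $e^{2dcN}$ on the disc $|n-n_0|\le R$. Subtracting its Taylor polynomial of degree $m-1$ at $n_0$, we get
\[
|p(e^\zeta)|\le(m+1)2^{1-m}e^{2dcN}.
\]
This is at most $e^{-cN}$ if $c$ is small and $N$ is large. Finally, let $N$ run through a rapidly increasing sequence.
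\end{proof}

\section{Proofs of the approximation theorems}

\subsection{Proof of Theorem \ref{thmce}}
\begin{proof}
(i) Choose $\rho'\in(\rho,1)$ so that $[\rho,1]^d\setminus[\rho',1]^d$ has measure less than $\e/2$, and let $D=\log(1/\rho')$. Under the substitution $x=\rho'e^t$, the set $E\cap[\rho',1]^d$ becomes a subset of $[0,D]^d$ of measure at least $\e/2$. Proposition \ref{proprem} applies with some $J=J(\Lambda,\rho,\e)$, and gives $|a_\la|(\rho')^{|\la|_1}\le C\sup_E|p|$. Multiply by $(\rho/\rho')^{|\la|_1}$ and sum.

(ii) Suppose that $p_n=\sum a_{n,\la}x^\la$ converges a.e.\ on $E$, and let $y\in(0,1)^d$ be a density point of $E$. By Egorov's theorem, there is $u\in(1,2)$ such that $p_n$ converges uniformly on a subset of $E\cap\prod[uy_i,2y_i]$ of positive measure. Rescale each variable by $2y_i$, and apply (i) with $\rho=u/2$. We get
\[
\sum_\la|a_{n,\la}-a_{m,\la}|\,(uy)^\la\to0\qquad\text{as }m,n\to\infty .
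\]
So the limits $a_\la=\lim a_{n,\la}$ exist, the series $\sum a_\la x^\la$ converges absolutely near $y$, and its sum at $y$ is $\lim p_n(y)$.

A domain of convergence is connected. So a limit that vanishes on a set of positive measure vanishes a.e.\ on $E$. Hence $\max(0,x_1-y_1)$ is not a limit, and $\m(\Lambda)$ is not dense.

(iii) One inclusion follows from (ii). For the other, if $f$ has such an extension, then $f(rx)$ is a uniform limit on $[0,1]^d$ of elements of $\m(\Lambda)$ for $r<1$, and $f(rx)\to f(x)$ in $L^2$ as $r\to1$.

Finally, suppose that $L_\Lambda(N)$ is not $o(N)$, and take $p_j$ from Lemma \ref{lemrich}. The series $f=\sum e^{cN_j/2}p_j$ converges uniformly on $[0,1]^d$. As a power series it converges absolutely near $0$, but not on all of $\D^d$. So $f$ has no holomorphic extension to $\D^d$.
\end{proof}

\subsection{Proof of Theorem \ref{thmas}}
\begin{proof}
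We use Proposition \ref{proprem} with $\Lambda=S_n$, $\e=1/2$, $J=0$ and $D=6C_0C_1w$. Let $\rho=e^{-D}$. If $p=\sum a_\la x^\la$ is in $\m(S_n)$, Chebyshev's inequality shows that $|p(\rho e^t)|\le C\|p\|_2$ on half of $[0,D]^d$. Therefore $|a_\la|\rho^{|\la|_1}\le C'\|p\|_2$, with $C'$ independent of $n$.

So if $p_n\in\m(S_n)$ and $p_n\to f$ in $L^2$, the $p_n$ form a normal family on $\rho\D^d$. Any limit function agrees with $f$ a.e.\ on $[0,\rho)^d$. If the exponents tend to infinity, all its Taylor coefficients vanish.
\end{proof}

\subsection{Proof of Corollary \ref{cortn}}
\begin{proof}
Let $k=C_0N^{1-\alpha}L^\alpha$. The bound on multiplicities follows from \eqref{eqder}. Lift $E$ to a periodic subset of $\R^d$. By averaging, it fills a proportion at least $\e$ of some cube $Q(t,2k/N)$. Let $A$ be the largest modulus of a coefficient of $p$. Lemma \ref{lemtur}, and Lemma \ref{lemtwo} applied to $p(e^{i\zeta})$, give
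\[
A\le2^de^k\big(\sup_E|p|\big)^\theta\big((3N)^de^{4dk}A\big)^{1-\theta}.
\]
Solve for $A$, and use $\sup_{\T^d}|p|\le(3N)^dA$ and $\log(3N)\le Ck$.
\end{proof}

\section{Proofs of the two characterizations}

\subsection{Proof of Theorem \ref{thmfab}}
The passage from an inequality for exponential sums to a gap theorem follows Tur\'an's proof in one variable \cite{tur}.

\begin{proof}
(i) $\Rightarrow$ (ii). Let $f=\sum a_\la z^\la$ have domain of convergence $\Omega$, and suppose that it is regular at a boundary point. Take a small ball about this point, and remove the coordinate hyperplanes. What remains is connected and meets $\Omega$. It is not contained in $\Omega$, since it has points all of whose coordinates are larger in modulus than those of the center. So $f$ is regular at a boundary point with no zero coordinate. After rescaling, this point is $\one$. Then $f$ is holomorphic on $\D^d\cup U$, for some ball $U$ about $\one$.

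For $q>1/2$, the set $\Delta_q=\{u\in\C:|1+u|\ge2q|u|\}$ is the closed disc with diameter $[-1/(2q+1),1/(2q-1)]$. Note that $\Delta_1\subset\D\cup\{1\}$. By compactness there are $q<1$ and $r>0$ such that $f(ue^\zeta)$ is holomorphic on a neighborhood of $\{u\in\Delta_q,\ |\zeta|\le r\}$. Let
\[
G_n(\zeta)=\frac1{2\pi i}\int_{\partial\Delta_q}\left(\frac{1+u}{2u}\right)^{2n}f(ue^\zeta)\,\frac{du}u
=4^{-n}\sum_{|\la|_1\le2n}\binom{2n}{|\la|_1}a_\la e^{\la\cdot\zeta}.
\]
Then $|G_n|\le Cq^{2n}$ for $|\zeta|\le r$. By (i), Lemma \ref{lemtur} applies with $N=2n$ and $k=o(n)$. As $4^{-n}\binom{2n}n\ge1/(2n+1)$, we get
\[
|a_\la|\le e^{o(n)}q^{2n},\qquad|\la|_1=n .
\]
So $\one\in\Omega$, a contradiction.

(ii) $\Rightarrow$ (i). If (i) fails, take $p_j$ from Lemma \ref{lemrich}. The power series $\sum p_j$ converges absolutely on $\D^d$ but not at $\one$, so $\one$ is a boundary point of its domain of convergence. As a series of polynomials it converges uniformly near $\one$. So it is regular there.
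\end{proof}

\subsection{Proof of Theorem \ref{thmthin}}
\begin{lem}\label{lemlag}
For $\e,\beta>0$ there are $\tau_0,\gamma>0$ with the following property. Let $f$ be entire on $\C$, with $|f(t)|\le e^{\tau_0N}$ for $|t|\le5N$. If $|f|\le e^{-\beta N}$ at $\e N$ or more integers in $[-N,N]$, then $|f(t)|\le3e^{-\gamma N}$ for $|t|\le N$.
\end{lem}
\begin{proof}
Choose $0<\e'\le\min(\e,1)$ with $\e'\log(4e/\e')\le\beta/2$. Interpolate $f$ at $m+1=\lceil\e'N\rceil$ of the given integers. For $|t|\le N$, the moduli of the Lagrange basis polynomials have sum at most
\[
\sum_{i=0}^m\frac{(2N)^m}{i!\,(m-i)!}=\frac{(4N)^m}{m!}\le e^{\beta N/2}.
\]
By Hermite's formula on the circle of radius $5N$, the interpolation error is at most $\frac54\,2^{-\e'N}e^{\tau_0N}$. Take $\tau_0=\e'/2$ and $\gamma=\min(\beta/2,\e'/6)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmthin}]
(i) $\Leftrightarrow$ (ii). This is the usual duality. A nonzero continuous functional $\phi$ on the holomorphic functions on $\{|\zeta|<r\}$ gives a nonzero entire function $F(w)=\phi(e^{w\cdot\zeta})=O(e^{dr|w|})$. Conversely, if $F(w)=\sum c_\nu w^\nu=O(e^{\tau|w|})$ with $\tau<r$, Cauchy's estimates show that $\phi(g)=\sum c_\nu\partial^\nu g(0)$ is a continuous functional that gives $F$. Now use the Hahn-Banach theorem.

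\medskip
(iii) $\Rightarrow$ (ii). We prove a stronger statement by induction on $d$. If $\Lambda$ is not thin and $\beta>0$, there is $\tau>0$ such that every entire function with
\[
|F(w)|\le Ce^{\tau|w|}\ \text{ on }\C^d,\qquad|F(\la)|\le Ce^{-\beta|\la|}\ \text{ on }\Lambda
\]
is zero.

If $d\ge2$, a change of basis lets us assume that $\Lambda_{v,\e}$ is not thin, where $v=(0,\dots,0,1)$. If $d=1$, choose $\e$ so that $\#(\Lambda\cap B_N)\ge\e N$ for infinitely many $N$, and omit $\mu$ below. Suppose that the line $\{\mu\}\times\Z$ contains at least $\e N$ points of $\Lambda\cap B_N$, where $N\ge4/\e$. Then $|\mu|\le N$, and at least $\e N/4$ of these points have $|\la|\ge\e N/4$. If $\tau$ is small, Lemma \ref{lemlag} gives
\[
|F(\mu,t)|\le3Ce^{-\gamma N},\qquad|t|\le1,
\]
with $\gamma=\gamma(\e,\beta)>0$. For $d=1$, let $N\to\infty$ to get $F=0$. For $d\ge2$, the values $N<4/\e$ account for only finitely many $\mu$. So $F(\mu,t)=O(e^{-\gamma|\mu|})$ on $\Lambda_{v,\e}$. If $\tau$ is small enough, the inductive hypothesis gives $F(\cdot,t)=0$ for each $|t|\le1$. Hence $F=0$.

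\medskip
(ii) $\Rightarrow$ (iii). We show by induction on $d$ that a thin set $\Lambda$ lies in the zero set of a nonzero entire function of arbitrarily small exponential type.

Fix $\e>0$. If $d=1$, let $\Lambda'=\Lambda$. If $d\ge2$, obtain $\Lambda'$ from $\Lambda$ by removing the $\e$-rich lines parallel to primitive vectors $v$ with $|v|\le4/\e$. There are finitely many such $v$. Apply the inductive hypothesis to each $\Lambda_{v,\e}$, compose with the quotient map, and multiply. This gives nonzero functions of arbitrarily small type that vanish on $\Lambda\setminus\Lambda'$.

A line in any other direction has at most $\e N/2+1$ points in $B_N$. So in every dimension $L_{\Lambda'}(N)\le\e N$ for large $N$. Let $\delta=C_0\e^\alpha$. For large $j$, let $N=2^j$, $n=\lceil\delta N\rceil$ and $S=\Lambda'\cap(B_N\setminus B_{N/2})$, so that $\#S\le e^n$. For $\la\in S$, let $P_\la$ be the polynomial of size at most $n$ from Theorem \ref{thmint}, and choose $i(\la)$ with $|\la_{i(\la)}|>N/2$. Then
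\[
Q_j(w)=1-\sum_{\la\in S}\left(\frac{w_{i(\la)}}{\la_{i(\la)}}\right)^nP_\la(w)
\]
vanishes on $S$, and $Q_j(0)=1$.

Put $u=|w|/N$. As $\deg P_\la\le n$, we have $|P_\la(w)|\le e^n\max(1,u)^n$. Therefore
\[
|Q_j(w)-1|\le(15u)^n\max(1,u)^n .
\]
Thus $|Q_j-1|\le2^{-n}$ if $u\le1/30$, and $|Q_j|\le(60u)^{2n}$ otherwise. So the product of the $Q_j$ converges to an entire function $F$ with $F(0)=1$ and
\[
\log|F(w)|\le O(1)+\sum_{2^j<30|w|}4\delta\,2^j\log\frac{60|w|}{2^j}\le O(1)+C\delta|w|,
\]
where $C$ is absolute. The function $F$ vanishes at all but finitely many points of $\Lambda'$, and a polynomial factor takes care of these. As $\delta\to0$ with $\e$, the proof is complete.
\end{proof}

\end{document}
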